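\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{iconj}[ithm]{Conjecture}
\newtheorem{icor}[ithm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Dc}{D_{\rm cris}}
\newcommand{\nm}{\lvert\cdot\rvert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rec}{rec}
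\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[On the rank zero $p$-converse in higher dimension]{On the rank zero $p$-converse in higher dimension: minimal weights and primes of arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an imaginary quadratic field, and let $\Pi$ be a conjugate self-dual cohomological cuspidal representation of $\GL_{2m}$ over $K$, of balanced weight and root number $+1$. We prove that if $L(\frac12,\Pi)=0$, then the $p$-adic Bloch--Kato Selmer group of $\Pi$ is nonzero. This holds for every prime $p$ split in $K$, whatever the ramification of $\Pi$ at $p$, and for every other prime at which $\Pi$ is unramified. Nothing is assumed about the residual representation, and no gap is required between the Hodge--Tate weights. In particular, the result applies to the odd symmetric powers of elliptic curves, including at Eisenstein primes, at additive primes, and at $p=2$.
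\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Statement of the main results}

Let $E/\Q$ be an elliptic curve and $p$ a prime. The rank zero \emph{$p$-converse} is the assertion that $L(E,1)\neq0$ whenever ${\rm Sel}_{p^\infty}(E/\Q)$ is finite. Castella--Grossi--Lee--Skinner \cite{CGLS} proved it at the odd, good, non-anomalous Eisenstein primes, and a proof for all $E$ and $p$ has been announced in \cite{OAI}. The conjectures of Bloch--Kato \cite{BK} predict the same implication in every dimension, and this is the subject of the present paper.

Let $K$ be an imaginary quadratic field, with complex conjugation $c$. We call a cuspidal automorphic representation $\Pi$ of $\GL_{2m}(\A_K)$ \emph{balanced} if $\Pi^c\simeq\Pi^\vee$ and the parameter of $\Pi_\infty$ is $\bigoplus_i(z/\bar z)^{a_i}$, with
\[
a_1>\dots>a_m>0>a_{m+1}>\dots>a_{2m},\qquad a_i\in\tfrac12+\Z.
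\]
The $a_i$ are the \emph{weights} of $\Pi$. The main examples are cuspidal base changes of regular algebraic representations of symplectic type over $\Q$, and their twists by ring class characters. The \emph{minimal} weights $\pm\frac12,\dots,\pm(m-\frac12)$ are those of the $(2m-1)$-st symmetric power of an elliptic curve.

Fix an isomorphism $\C\simeq\Qb$, and normalize the local Langlands correspondence $\rec$ so that uniformizers correspond to geometric Frobenius elements. By \cite{CH,Car1,Car2}, $\Pi$ is tempered, and there is a semisimple representation $V_\Pi$ of $G_K$, de Rham above $p$, with
\[
{\rm WD}(V_\Pi\vert_{G_w})^{\rm F\text{-}ss}\simeq\rec(\Pi_w\nm^{1/2})
\]
at every finite place $w$. It is pure of weight $-1$, and $L(V_\Pi,0)=L(\frac12,\Pi)$. Let $\rH^1_f(K,V_\Pi)$ be its Bloch--Kato Selmer group.

\begin{iconj}[Bloch--Kato]\label{conj:A}
If $L(\frac12,\Pi)=0$, then $\rH^1_f(K,V_\Pi)\neq0$.
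\end{iconj}

When the root number is $-1$, this is a consequence of the $p$-parity conjecture. We consider the case about which parity says nothing:
\begin{equation}\label{sgn}
\varepsilon(\tfrac12,\Pi)=+1.\tag{sgn}
\end{equation}
Our only condition on $p$ is the following:
\begin{equation}\label{loc}
\text{if $p$ does not split in $K$, then the parameter of $\Pi$ above $p$ has the form $X\oplus X^{c\vee}$.}\tag{loc}
\end{equation}
It is empty for split primes, and it holds whenever $\Pi$ is unramified above $p$ (Lemma~\ref{lem:unr}).

\begin{ithm}\label{thm:B}
Let $\Pi$ be a balanced cuspidal representation of $\GL_{2m}(\A_K)$ satisfying \eqref{sgn}, and let $p$ be any prime satisfying \eqref{loc}. Then Conjecture~\ref{conj:A} holds.
\end{ithm}

Note that $p=2$ is allowed, and that neither $V_\Pi$ nor its reduction is assumed to be irreducible. At a split prime $\Pi$ may be supercuspidal. Most importantly for applications, $\pm\frac12$ may be weights of $\Pi$. Together with the work of Newton--Thorne \cite{NT}, Theorem~\ref{thm:B} therefore gives a $p$-converse for symmetric powers. For a newform $f$ of even weight on $\Gamma_0(N)$, write $V_f$ for the self-dual twist of its $p$-adic representation, so $V_f=V_pE$ if $f$ corresponds to $E$.

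\begin{icor}\label{cor:C}
Let $f$ be a newform of even weight on $\Gamma_0(N)$ without complex multiplication, $n\geqslant1$ an odd integer, and $\chi$ a ring class character of $K$. Assume that $L(s,\Sym^nf/K\otimes\chi)$ has root number $+1$. Then for every prime $p$ which splits in $K$ or does not divide $N$,
\[
\rH^1_f\bigl(K,(\Sym^nV_f)(\tfrac{1-n}2)\otimes\chi\bigr)=0\quad\Longrightarrow\quad L(\tfrac12,\Sym^nf/K\otimes\chi)\neq0.
\]
\end{icor}

\subsection{Method of proof and outline of the paper}

Following Ribet \cite{Rib}, we obtain the Selmer class from a limit of irreducible Galois representations. As in \cite{BC1,BC2,SU}, the semisimplified limit contains $\Q_p\oplus V_\Pi\oplus\Q_p(1)$, and extensions of $\Q_p$ by $\Q_p(1)$ are ruled out because $\cO_K^\times$ is finite. The Galois-theoretic argument is given in \S\ref{sec:alg}.

The vanishing of the $L$-value is used in \S\ref{sec:an}. There we consider the representation of a quasi-split unitary group which is at every place the Langlands quotient attached to an Arthur parameter $\Pi'\boxplus\mathbf 1[2]$, with $\Pi$ a summand of $\Pi'$. It is cuspidal if $L(\frac12,\Pi)=0$. If $\pm\frac12$ are weights of $\Pi$, its infinitesimal character is singular, but it is still holomorphic. The idea of deforming such a form is taken from the work of Hernandez \cite{Her1,Her2} on ${\rm U}(2,1)$.

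Our form may have infinite slope at $p$, in which case it lies on none of the usual eigenvarieties. However, to vary only the \emph{scalar} part of the weight, it is enough to have a nonzero eigenvalue for the Siegel $U_p$-operator. We arrange this through the choice of $\Pi'$. For split $p$ we take
\[
\Pi'=\Pi\boxplus\Pi_1\boxplus\dots\boxplus\Pi_m,
\]
where the $\Pi_i$ come from modular forms with trivial Selmer group. All of $\Pi_p$ then fits inside one block of the Siegel Levi subgroup, where its nature is irrelevant. In \S\ref{sec:cong}, a variant of Coleman's method \cite{Col} gives classical cusp forms of large weight converging to our form, without any classicality theorem.

Along the way we follow one exponent of a Jacquet module at each bad place. In the limit it becomes a Galois invariant or, above $p$, a crystalline period as in \cite{Kis}. This gives all the local conditions at once. The pieces are assembled in \S\ref{sec:proof}.

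\subsection{Examples}

Suppose that every prime dividing $N$ splits in $K$, and take $\chi=1$. Then $\Sym^{2m-1}f/K$ has root number $(-1)^m$, so Corollary~\ref{cor:C} applies to $\Sym^3f,\Sym^7f,\Sym^{11}f,\dots$ at \emph{every} prime $p$. For instance, one may take $K=\Q(\sqrt{-7})$ and the curve
\[
E:y^2=x^3+x^2+x+1
\]
of conductor $128$. For this curve $E[2]$ is reducible and the local representation at $2$ is supercuspidal.

\subsection{Relation to previous works}

Skinner--Urban \cite{SU} obtained Conjecture~\ref{conj:A} in arbitrary dimension and for both signs, by deforming Eisenstein series of finite slope. For sign $+1$ they obtain two independent classes. Bella\"iche--Chenevier \cite{BC2} treat sign $-1$ for representations crystalline at $p$. Wan \cite{Wan} allows CM fields and non-self-dual twists, for forms which are unramified and ordinary at an odd split prime and residually irreducible. The theorems of \cite{SU,Wan} require that $\pm\frac12$ not be weights, which excludes every symmetric power of an elliptic curve, and none of these works allows supercuspidal components at $p$. Theorem~\ref{thm:B} removes both restrictions.

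The weights $\pm\frac12$ have been reached before in small dimension; see \cite{Her1,Her2} for Hecke characters and \cite{Urb} for elliptic curves of finite slope. When $n=1$, $\chi=1$, and $f$ corresponds to an elliptic curve, Corollary~\ref{cor:C} is contained in the theorem announced in \cite{OAI}; see also \cite{BT1,BT2}. For odd $p$, that proof also uses a parameter containing $\mathbf 1[2]$, on ${\rm U}(3,1)$, but it passes through Heegner points and tame deformations. Our proof uses no algebraic cycles and no $p$-adic $L$-functions attached to $\Pi$.

We rely on Mok's classification \cite{Mok}, whose outstanding ingredients are supplied in \cite{AGIKMS,HD}.

\subsection{What is not proved}

Under \eqref{sgn} one expects a nonzero Selmer group to have dimension at least two; we construct one class. We do not treat root number $-1$. When $\Pi$ comes from $\Q$, we do not determine the sign of complex conjugation on our class. Finally, over larger CM fields the argument may produce the class of a unit instead, and so gives no conclusion.

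\section{Algebraic side}\label{sec:alg}

The goal of this section is Theorem~\ref{thm:alg}, which extracts a Selmer class from a sequence of Galois representations.

Fix a finite extension $L/\Q_p$ with ring of integers $\cO$, and a finite set of primes $S$ containing $p$. We write $w\mid S$ for a place of $K$ above $S$, and $G_{K,S}$ for the Galois group of the maximal extension of $K$ unramified outside $S$. Representations are continuous, with coefficients in $L$. A sequence of representations \emph{converges} if, in suitable bases, its terms take values in $\GL_d(\cO)$ and converge uniformly. By Hermite--Minkowski, there are finitely many homomorphisms $G_{K,S}\to\GL_d(\cO/p^k)$ for each $k$. Hence every sequence of homomorphisms $G_{K,S}\to\GL_d(\cO)$ has a convergent subsequence.

\subsection{Local conditions in the limit}

Fix an integer $C\geqslant0$. For a representation $U$ of the decomposition group $G_w$, put
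\[
\cF_w(U)=\begin{cases}U^{G_w}&\text{if $w\nmid p$,}\\ \Dc(U)^{\varphi=1}\cap{\rm Fil}^{-C}D_{\rm dR}(U)&\text{if $w\mid p$.}\end{cases}
\]
This functor is left exact. In particular, it kills $U$ if it kills all the Jordan--H\"older factors of $U$.

\begin{lemma}\label{lem:closed}
Let $U_n$ be representations of $G_w$ converging to $U$. If $\cF_w(U_n)\neq0$ for infinitely many $n$, then $\cF_w(U)\neq0$.
\end{lemma}

\begin{proof}
For $w\nmid p$, take a limit of invariant lines in the compact space $\mathbb P^{d-1}(L)$. For $w\mid p$, the space $\cF_w(U)$ is the $\rH^0$ of the $(\varphi,\Gamma)$-module $t^{-C}D_{\rm rig}^\dagger(U)$, by \cite{Ber}. Let ${\rm Sp}(R)$ be an affinoid neighbourhood of $U$ in the generic fibre of the lifting ring of its reduction. For large $n$, the $U_n$ are points of ${\rm Sp}(R)$ tending to $U$. By \cite[\S4.4]{KPX}, the $(\varphi,\Gamma)$-cohomology of the corresponding family is computed, compatibly with specialization, by a complex $C^0\to C^1\to C^2$ of finite projective $R$-modules. The set of points at which $C^0\to C^1$ is not injective is Zariski closed, so it contains $U$.
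\end{proof}

\subsection{Construction of Selmer classes}

Let $W$ be a semisimple representation of $G_{K,S}$ with
\begin{equation}\label{eq:W}
\cF_w(W)=0\quad\text{for all $w\mid S$.}
\end{equation}
In particular, $W$ does not contain the trivial representation $\mathbf 1$. Let $\rho_n$ be a sequence of semisimple representations of $G_{K,S}$ of dimension $1+\dim W$ such that:
\begin{itemize}
\item[(a)] $\tr\rho_n$ converges uniformly to $1+\tr W$;
\item[(b)] for each $w\mid S$ there are characters $\chi_{n,w}$ of $G_w$, converging to $\mathbf 1$, with $\cF_w(\rho_n\otimes\chi_{n,w})\neq0$.
\end{itemize}

\begin{lemma}\label{lem:constituent}
After passing to a subsequence, there are irreducible summands $\rho_n'\subset\rho_n$, of constant dimension $d$, and a summand $W'\subset W$, such that $\tr\rho_n'\to1+\tr W'$ and $\cF_w(\rho_n'\otimes\chi_{n,w})\neq0$ for all $n$ and all $w\mid S$.
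\end{lemma}

\begin{proof}
We may number the irreducible summands of the $\rho_n$ and assume that each has constant dimension and converges. By (a), the semisimplifications of the limits add up to $\mathbf 1\oplus W$, so exactly one of them contains $\mathbf 1$. Let $\rho_n'$ be the corresponding summand and $\rho_n''$ the sum of the others. By \eqref{eq:W}, $\cF_w$ kills the limit of the $\rho_n''$. Lemma~\ref{lem:closed} gives $\cF_w(\rho_n''\otimes\chi_{n,w})=0$ for large $n$, and we conclude by (b).
\end{proof}

\begin{theorem}\label{thm:alg}
If $d>1$, then $\rH^1_f(K,W)\neq0$.
\end{theorem}

\begin{proof}
Choose $e\in L[G_{K,S}]$ acting as $1$ on $\mathbf 1$ and as $0$ on $W$. The characteristic polynomial of $\rho_n'(e)$ tends to $(x-1)x^{d-1}$. By Hensel's lemma, for large $n$ this operator has an eigenvector $v_n$, defined over $L$, whose eigenvalue tends to $1$. Since $\rho_n'$ is irreducible, the orbit of $v_n$ spans a stable lattice. Choose a basis of this lattice of the form $g_{n,1}v_n,\dots,g_{n,d}v_n$, with $g_{n,i}\in G_{K,S}$. Writing everything in these bases and passing to a subsequence, we may assume that
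\[
\rho_n'\to\rho,\qquad v_n\to v,\qquad g_{n,i}\to g_i.
\]
The vectors $\rho(g_i)v$ form the standard basis, and $\rho(e)v=v$. Thus $\rho$ is generated by a vector fixed by $e$, so no constituent of $W$ is a quotient of $\rho$.

As $\rho^{ss}=\mathbf 1\oplus W'$, it follows that there is a surjection $\rho\to\mathbf 1$, whose kernel $M$ has semisimplification $W'\neq0$. Pushing out along an irreducible quotient $X$ of $M$ gives an extension
\begin{equation}\label{eq:ext}
0\to X\to\mathcal E\to\mathbf 1\to0.
\end{equation}
It is non-split, since $X$ is not a quotient of $\rho$, and it is unramified outside $S$.

Let $w\mid S$. We have $\cF_w(\rho)\neq0$ by Lemma~\ref{lem:closed}, and $\cF_w(M)=0$ by \eqref{eq:W}. Hence $\cF_w(\rho)\to\cF_w(\mathbf 1)=L$ is onto, and so is $\cF_w(\mathcal E)\to L$. For $w\nmid p$, this says that \eqref{eq:ext} splits over $G_w$. For $w\mid p$, it says that $1$ lifts to $\Dc(\mathcal E)$, so the class of \eqref{eq:ext} dies in $\rH^1(K_w,B_{\rm cris}\otimes X)$. Therefore $\rH^1_f(K,X)\neq0$, and $X$ is a direct summand of $W$.
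\end{proof}

\section{Analytic side}\label{sec:an}

In this section we turn the vanishing of a central value into the existence of a holomorphic cusp form (Theorem~\ref{thm:cusp}). Parabolic induction and Jacquet modules are normalized. We write $\nm$ for the module character of $\A_K^\times$ and for its local components, so $|z|=z\bar z$ at infinity.

\subsection{Unitary groups}\label{subsec:U}

Let $G_r={\rm U}(r,r)$ be the unitary group of the skew-Hermitian $K$-space with basis $e_1,\dots,e_r,e_1',\dots,e_r'$, where $\cL=\langle e_i\rangle$ and $\cL'=\langle e_i'\rangle$ are isotropic and $(e_i,e_j')=\delta_{ij}$. The stabilizer of $\cL$ is the Siegel parabolic. Let $P$ be the stabilizer of $Ke_1$, with Levi subgroup ${\rm Res}_{K/\Q}\mathbb G_m\times G_{r-1}$, and let $Q\subset P$ be the stabilizer of the flag $Ke_1\subset\cL$.

For a prime $\ell$, we view $K_\ell^\times=(K\otimes\Q_\ell)^\times$ inside $G_r(\Q_\ell)$ through the first factor of this Levi subgroup. A character $\mu$ of $K_\ell^\times$ is a \emph{$P$-exponent} of a representation of $G_r(\Q_\ell)$ if $K_\ell^\times$ acts by $\mu$ on an irreducible subquotient of its Jacquet module along $P$. We define $Q$-exponents in the same way. Every $Q$-exponent is a $P$-exponent.

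The symmetric domain $\mathfrak D_r=\{Z\in M_r(\C):i({}^t\bar Z-Z)>0\}$ carries the usual automorphy factor, with values in $\GL_r(\C)\times\GL_r(\C)$. A \emph{weight} for $G_r$ is an irreducible algebraic representation $\tau$ of this group, which we denote by its highest weight $(k_1,\dots,k_r;l_1,\dots,l_r)$. Put $\kappa=\det\boxtimes\det$. A Harish-Chandra module is \emph{holomorphic of weight $\tau$} if its tensor product with $\tau$ has a nonzero vector fixed by the maximal compact subgroup and killed by $\mathfrak p^-$. If it is irreducible, its infinitesimal character is then
\begin{equation}\label{eq:inf}
\{k_i-i+\tfrac12\}_{i\leqslant r}\cup\{-l_i+i-\tfrac12\}_{i\leqslant r}.
\end{equation}

By \cite[Thms.~2.5.1 and 2.5.2]{Mok}, the discrete spectrum of $G_r$ is described by parameters $\psi=\boxplus_i\Pi_i[d_i]$, with $\Pi_i$ cuspidal and conjugate self-dual. A tensor product $\Sigma$ of members of the local packets of $\psi$ is discrete automorphic if the product of its local characters equals Arthur's character $\epsilon_\psi$ on the global component group. Every discrete automorphic representation arises in this way. The parameter is \emph{generic} if all $d_i=1$. For a finite place $w\mid\ell$ of $K$, put
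\[
\phi_{\psi,w}=\bigoplus_i\bigoplus_{k=1}^{d_i}\rec\bigl(\Pi_{i,w}\nm^{(d_i+1)/2-k}\bigr).
\]
If $\ell$ splits, then $\Sigma_\ell$ is the representation of $\GL_{2r}(K_w)$ with parameter $\phi_{\psi,w}$.

Call $\Sigma$ \emph{regular} if its infinitesimal character consists of distinct elements of $\frac12+\Z$. Each $\Pi_i$ is then a twist of a regular algebraic conjugate self-dual representation. By \cite{CH,Car1,Car2}, the $\Pi_i$ are tempered, and there is a semisimple representation $\rho(\Sigma)$ of $G_K$ with
\begin{equation}\label{eq:lgc}
{\rm WD}(\rho(\Sigma)\vert_{G_w})^{\rm F\text{-}ss}\simeq\phi_{\psi,w}\otimes\nm^{1/2}
\end{equation}
for all finite $w$. It is de Rham above $p$, and each jump of its Hodge filtration has the form $\pm a-\frac12$, with $a$ in the infinitesimal character. In our conventions $\Q_p(1)$ has jump $-1$ and crystalline Frobenius $p^{-1}$.

\subsection{Exponents and parameters}

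\begin{lemma}\label{lem:exp}
Let $\Sigma$ be a regular discrete automorphic representation of $G_r$. Assume that its parameter $\psi$ is either generic, or of the form $\phi\boxplus\xi[2]$ with $\phi$ generic and $\xi$ a character. Let $w\mid\ell$ be a finite place of $K$.
\begin{itemize}
\item[(i)] If $\mu$ is a $P$-exponent of $\Sigma_\ell$, then $\mu\vert_{K_w^\times}$ occurs in the kernel of the monodromy operator of $\phi_{\psi,w}$.
\item[(ii)] If $K$ and $\Sigma$ are unramified at $\ell$, then $\phi_{\psi,w}$ is unramified.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta$ be an essentially square-integrable representation of $\GL_k(K_w)$ with a nonzero Jacquet module of type $(1,k-1)$. Then $\delta$ is the twist of the Steinberg representation by a character $\nu$. The group $\GL_1$ acts on that Jacquet module by $\nu\nm^{(k-1)/2}$, and this character is the kernel of monodromy in $\rec(\delta)$.

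If $\ell$ splits, then $\Sigma_\ell$ is a subquotient of a product of essentially square-integrable representations whose parameters add up to $\phi_{\psi,w}$. So (i) follows from the geometric lemma, and (ii) is clear.

Suppose that $\ell$ does not split and $\psi$ is generic. Then $\Sigma_\ell$ is tempered with parameter $\phi_{\psi,w}$, which gives (ii). It is a summand of a representation induced from a discrete series $\delta_1\otimes\dots\otimes\delta_a\otimes\sigma$, and
\[
\phi_{\psi,w}=\phi_\sigma\oplus\bigoplus_i\bigl(\rec(\delta_i)\oplus\rec(\delta_i^{c\vee})\bigr).
\]
By the geometric lemma, $\mu$ comes from some $\delta_i$ or $\delta_i^{c\vee}$, and then we conclude as above, or it is an exponent of $\sigma$. In the latter case, write $\mu=\nu\nm^x$ with $\nu$ unitary and $x$ real. Then $\phi_\sigma$ contains the twist by $\nu$ of the Steinberg parameter of dimension $2x+1$; see \cite[Lem.~3.6]{MT} and \cite[\S3.4]{MR}. This gives (i).

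Finally, suppose that $\ell$ does not split and $\psi=\phi\boxplus\xi[2]$. Apply the character identity \cite[Thm.~3.2.1]{Mok} to the element $s_\psi$, which is $1$ on $\phi$ and $-1$ on $\xi[2]$. It expresses the sum of the members of the local packet of $\psi$, all with positive sign, as the endoscopic transfer of a stable character $\Theta_1\otimes\Theta_2$ of $G_{r-1}\times G_1$. Here $\Theta_1$ is the sum of the tempered packet of $\phi$, and $\Theta_2$ is a one-dimensional representation, with exponent $\xi_w\nm^{-1/2}$. Transfer commutes with Jacquet modules \cite{Hir}, so $\mu$ is an exponent of $\Theta_1$ or $\Theta_2$, and (i) follows from the tempered case. For (ii), evaluate the same identity on the unit of the spherical Hecke algebra. By the fundamental lemma, both $\Theta_i$ contain unramified representations.
\end{proof}

\subsection{A non-tempered cusp form}

Let $\Pi_0,\dots,\Pi_t$ be balanced cuspidal representations satisfying \eqref{sgn}, and let $2h$ be the dimension of $\Pi'=\Pi_0\boxplus\dots\boxplus\Pi_t$. Assume that the weights $a_1>\dots>a_{2h}$ of $\Pi'$ are distinct, and that
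\begin{equation}\label{eq:sym}
\text{for each $j$, the weights $a_j$ and $a_{2h+1-j}$ belong to the same $\Pi_i$.}
\end{equation}
The $\Pi_i$ are conjugate-symplectic, as one sees at infinity, so $\Pi'$ is a generic parameter for $G_h$. Fix a global Whittaker datum. For each prime $\ell$, let $\sigma_\ell$ be the generic member of the tempered packet of $\Pi'$. Let $\sigma_\infty$ be the holomorphic discrete series in the packet at infinity.

Put $r=h+1$. For every place $v$ of $\Q$, let $J_v$ be the Langlands quotient of $\Ind_P^{G_r}(\nm^{1/2}\otimes\sigma_v)$. Equivalently, $J_v$ is the unique irreducible subrepresentation
\begin{equation}\label{eq:sub}
J_v\subset\Ind_P^{G_r}(\nm^{-1/2}\otimes\sigma_v).
\end{equation}

\begin{lemma}\label{lem:hol}
The representation $J_\infty$ is holomorphic.
\end{lemma}

\begin{proof}
By \eqref{eq:inf}, $\sigma_\infty$ has weight $\tau_0=(k_1,\dots,k_h;l_1,\dots,l_h)$, where $k_i=a_i+i-\frac12$ and $l_i=-a_{2h+1-i}+i-\frac12$. Since $a_h\geqslant\frac12$ and $a_{h+1}\leqslant-\frac12$, we have $k_h,l_h\geqslant h$. Hence
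\[
\tau_1=(k_1,\dots,k_h,h;\,l_1,\dots,l_h,h)
\]
is a weight for $G_r$. It contains $\tau_0$ as the subspace on which the complementary $\GL_1\times\GL_1$ acts by $(x,y)\mapsto(xy)^h$.

We use the section that defines holomorphic Klingen Eisenstein series of weight $\tau_1$. For $Z\in\mathfrak D_r$, let $Z_*\in\mathfrak D_h$ be obtained by deleting the row and column of $e_1$. If $F:\mathfrak D_h\to\tau_0$ is holomorphic, then so is the $\tau_1$-valued function $\widetilde F(Z)=F(Z_*)$. For the slash action of weight $\tau_1$, it is fixed by the unipotent radical of $P$ and multiplied by $|z|^h$ under $z\in\C^\times$, and the map $F\mapsto\widetilde F$ is $G_h(\R)$-equivariant. Now $\sigma_\infty$ is the representation generated by the functionals of evaluation at the base point of $\mathfrak D_h$, and $\delta_P^{1/2}(z)=|z|^{h+1/2}$. Thus
\[
g\longmapsto\bigl(F\mapsto(\widetilde F|g)(i1_r)\bigr)
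\]
is a nonzero holomorphic vector of weight $\tau_1$ in $\Ind_P^{G_r}(\nm^{-1/2}\otimes\sigma_\infty)$. It generates a lowest weight submodule, which contains $J_\infty$ by \eqref{eq:sub}. Every nonzero submodule of a lowest weight module has nonzero vectors killed by $\mathfrak p^-$, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:cusp}
If $L(\frac12,\Pi_0)=0$, then $J=\bigotimes_vJ_v$ is a holomorphic cuspidal automorphic representation of $G_r$.
\end{theorem}

\begin{proof}
Let $\psi=\Pi'\boxplus\mathbf 1[2]$. The values of $\epsilon_\psi$ are products of the root numbers $\varepsilon(\frac12,\Pi_i)$, so $\epsilon_\psi=1$. By \cite[Prop.~8.4.1]{Mok}, $J_v$ belongs to the local packet of $\psi$. Its character is that of $\sigma_v$, extended trivially to the generator attached to $\mathbf 1[2]$. For finite $v$, this character is trivial.

At infinity, a member of the discrete series packet of $G_h$ is given by signs $s_1,\dots,s_{2h}$, which record the factor of ${\rm U}(h)\times{\rm U}(h)$ to which each $a_j$ is assigned. The generic member has alternating signs $s_j^\circ$, and the character of a general member takes the value $s_js_j^\circ$ on the $j$-th generator \cite{She}. For $\sigma_\infty$, both $s_j$ and $s_j^\circ$ change sign under $j\mapsto2h+1-j$. By \eqref{eq:sym}, its character is therefore trivial on the global generator attached to each $\Pi_i$. The multiplicity formula shows that $J$ is discrete automorphic.

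Suppose that $J$ is residual, with cuspidal support $\pi_1\otimes\dots\otimes\pi_a\otimes\sigma'$, where $a\geqslant1$. Comparing Satake parameters and using \cite{JS}, we see that $\boxplus_i(\pi_i\boxplus\pi_i^{c\vee})$ is a summand of $\Pi'\boxplus\nm^{1/2}\boxplus\nm^{-1/2}$. The $\Pi_i$ are distinct and conjugate self-dual. So $a=1$, $\pi_1=\nm^{\pm1/2}$, and $\sigma'$ has parameter $\Pi'$. In particular, $\sigma'$ is tempered.

By the theory of Eisenstein series \cite{MW}, the global intertwining operator on $\Ind_P^{G_r}(\nm^s\otimes\sigma')$ must then have a pole at $s=\frac12$. On a vector unramified outside a finite set $T$ of places, this operator is
\[
\frac{L^T(s,\Pi')\,\zeta^T(2s)}{L^T(s+1,\Pi')\,\zeta^T(2s+1)}\prod_{v\in T}M_v(s).
\]
The local operators $M_v(s)$ are holomorphic for ${\rm Re}(s)>0$, by temperedness. At $s=\frac12$ the denominator is nonzero, and the simple pole of $\zeta^T(2s)$ is cancelled by the zero of $L^T(s,\Pi_0)$. So there is no pole, and $J$ is cuspidal. It is holomorphic by Lemma~\ref{lem:hol}.
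\end{proof}

\section{A congruence argument}\label{sec:cong}

In this section we approximate a holomorphic cusp form on $G=G_r$, $r\geqslant2$, by cusp forms of large weight. For a finite place $w\mid\ell$ of $K$, let $q_w$ be its norm. Let $z_w\in K_\ell^\times\subset G(\Q_\ell)$ be a uniformizer at $w$, with component $1$ at the other place above $\ell$ if there is one. If $\ell$ splits and $\Sigma_\ell$ is unramified, let $t_w(\Sigma)$ be the eigenvalue of the spherical Hecke operator attached to $z_w$.

\subsection{Statement}

\begin{theorem}\label{thm:cong}
Let $\Sigma$ be a cuspidal representation of $G$, holomorphic of weight $\tau$. Let $S\supsetneq\{p\}$ be a finite set of primes outside which $K$ and $\Sigma$ are unramified. Assume that $\nm^{-1/2}$ is a $P$-exponent of $\Sigma_\ell$ for every $\ell\in S$, and a $Q$-exponent of $\Sigma_p$. Then there are a finite extension $L/\Q_p$, a positive multiple $k_0$ of $p-1$, and for all large $n$ a cuspidal representation $\Sigma_n$, unramified outside $S$ and holomorphic of weight $\tau\otimes\kappa^{j_n}$ with $j_n=k_0p^n$, such that:
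\begin{itemize}
\item[(i)] For split $w\nmid S$, we have $t_w(\Sigma_n)\in L$, and $t_w(\Sigma_n)\to t_w(\Sigma)$ uniformly in $w$.
\item[(ii)] For $\ell\in S$, the representation $\Sigma_{n,\ell}$ has an unramified $P$-exponent $\mu_{n,\ell}$ for which the numbers
\[
\alpha_{n,w}=\begin{cases}q_w^{-1/2}\mu_{n,\ell}(z_w)&\text{if $w\mid\ell\neq p$,}\\ q_w^{j_n-1/2}\mu_{n,p}(z_w)&\text{if $w\mid p$,}\end{cases}
\]
lie in $L$ and tend to $1$.
\end{itemize}
\end{theorem}

Here ``unramified'' refers to the stabilizer of the lattice $\Lambda=\bigoplus\cO_Ke_i\oplus\bigoplus\mathfrak d^{-1}e_i'$, where $\mathfrak d$ is the different of $K$. This lattice is self-dual for the trace of the skew-Hermitian form. The proof of the theorem occupies the rest of this section.

Let $U\subset G(\A_f)$ be the principal congruence subgroup of $\Lambda$ whose level is a large power of $\prod_{\ell\in S}\ell$. Let $z_0\in G(\Q_p)$ act by $p$ on $\cL$ and by $p^{-1}$ on $\cL'$. We use the commuting operators $T_g=[UgU]$ for the following elements $g$:
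\begin{itemize}
\item[(1)] $z_w$, for $w\nmid p$ either split or above $S$, and the elements of $(\cO_K\otimes\Z_\ell)^\times$, for $\ell\in S$;
\item[(2)] $z_0$;
\item[(3)] $z_w$, for $w\mid p$.
\end{itemize}
For $\ell\in S$, the product of the elements $z$ at $\ell$ strictly contracts the unipotent radical of $P$, or of $Q$ if $\ell=p$. By \cite[\S4.1]{Cas}, in any admissible representation, the part of the $U_\ell$-invariants on which these $T_z$ are invertible maps isomorphically onto the corresponding invariants of the Jacquet module. There $T_g$ acts as $\delta^{-1/2}(g)g$, where $\delta$ is the modulus character.

Hence, if the level is large enough, $\Sigma$ contains a cusp form $F\neq0$ of weight $\tau$ and level $U$ with $T_gF=\lambda(g)F$ for all $g$ in the list, where
\begin{equation}\label{eq:lambda}
\lambda(z_0)\neq0,\qquad\lambda(g)=\delta_P^{-1/2}(g)|g|^{-1/2}\quad(g\in K_\ell^\times,\ \ell\in S).
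\end{equation}

\subsection{Neighbourhoods of the ordinary locus}

The quotient $Y=G(\Q)\backslash\mathfrak D_r\times G(\A_f)/U$ is a union of connected components of a PEL Shimura variety. It carries a principally polarized abelian scheme $A$ of dimension $2r$, with an action of $\cO_K$. The Hodge bundle of $A$ is the sum of two eigenbundles of rank $r$. From these we form the bundle $\cV$ attached to $\tau$ and the line bundle $\omega$ attached to $\kappa$; the latter is the determinant of the Hodge bundle. Let $Y^*$ be the Baily--Borel compactification, on which $\omega$ is ample. Let
\[
S_j\subset\rH^0(Y,\cV\otimes\omega^j)
\]
be the space of cusp forms. Through $\C\simeq\Qb$, we regard these objects, the Hecke correspondences, and $F$ as defined over a finite extension $L/\Q_p$.

For $y\in Y(\Qb)$, the semi-abelian model of $A_y$ gives a lattice in the fibre of the Hodge bundle, and hence in each eigenspace. After choosing a lattice in $\tau$, we obtain norms on the fibres of $\cV$ and $\omega$. Prime-to-$p$ quasi-isogenies induce isometries.

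Choose a Siegel modular form $H$ over $\Z_p$ lifting a power of the Hasse invariant, and let $k_0$ be its weight. We view $H$ as a section of $\omega^{k_0}$ on $Y^*$. The level structure identifies $A_y[p]$ with $\Lambda/p\Lambda$; let $\cL_y\subset A_y[p]$ be the image of $\cL\cap\Lambda$. For small rational $\epsilon\geqslant0$, put
\[
Y(\epsilon)=\{y:\ |H(y)|\geqslant p^{-\epsilon}\text{ and $\cL_y$ is the canonical subgroup of $A_y$}\}.
\]
We use the following standard facts; see \cite[\S\S3--4]{AIP}, and \cite[\S3.2]{Sch}, which includes $p=2$. If the Hodge height is small enough, the canonical subgroup exists, varies analytically, and is compatible with prime-to-$p$ isogenies. The quotient by a Lagrangian complement of it in $A_y[p]$ has Hodge height divided by $p$, and its canonical subgroup is the image of that of $A_y$.

Thus the condition on $\cL_y$ is open and closed. Since $Y^*$ is normal, $Y(\epsilon)$ is the complement of the boundary in a union $Y^*(\epsilon)$ of connected components of the affinoid $\{|H|\geqslant p^{-\epsilon}\}$. Let $B(\epsilon)$ be the Banach space of bounded sections of $\cV$ over $Y(\epsilon)$, with the supremum norm.

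\begin{lemma}\label{lem:B}
Let $0<\epsilon'<\epsilon$ be small.
\begin{itemize}
\item[(i)] The restriction map $B(\epsilon)\to B(\epsilon')$ is compact.
\item[(ii)] For every integer $s\geqslant0$, division by $H^s$ defines an injection $S_{k_0s}\hookrightarrow B(\epsilon)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth toroidal compactification $\pi:\overline Y\to Y^*$ mapping to a toroidal compactification of the Siegel moduli space of prime-to-$p$ level. The latter is proper over $\Z_p$ and carries a semi-abelian scheme \cite{FC}. So the norm extends to the canonical extension $\overline\cV$, and is locally equivalent to the norm of a trivialization. By the Riemann extension theorem \cite{Lut}, bounded sections extend over the boundary. Hence $B(\epsilon)$ is the space of sections of the coherent sheaf $\pi_*\overline\cV$ over $Y^*(\epsilon)$. Since $Y^*$ is proper, $Y^*(\epsilon')$ is relatively compact in $Y^*(\epsilon)$, and (i) follows.

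For (ii), it suffices to show that $Y(0)$ meets every geometric component of $Y$. Take a scalar matrix $Z\in\mathfrak D_r$ whose entry is the period of an elliptic curve $E_0$ with good ordinary reduction. Every component contains a point $(Z,g)$, and the abelian variety there is isogenous to $E_0^r\otimes\cO_K$. The multiplicative part of its rational Tate module is an isotropic free $K_p$-module of rank $r$. The group $G^{\rm der}(\Q_p)$ permutes such submodules transitively, and preserves each component by strong approximation. So we may choose $g$ such that the multiplicative part corresponds to $\cL\otimes\Q_p$, and then $(Z,g)\in Y(0)$.
\end{proof}

\subsection{Hecke operators}

Let $g$ be in our list, and write $UgU=\coprod_ig_iU$. After lifting $y$ to infinite level, we have points $yg_i$ and quasi-isogenies $\phi_i:A_y\to A_{yg_i}$, which replace the Tate lattice $\widehat\Lambda$ by $g_i\widehat\Lambda$. In any weight, $(T_gF')(y)=\sum_i\phi_i^*F'(yg_i)$. Let $b(g)$ be the valuation of the $\Q_p$-linear determinant of $g_p$ on $\cL\otimes\Q_p$. Then $b(g)=0$ in case (1), and $p^{b(z_w)}=q_w$ in case (3). Put
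\[
u_i(y)=p^{k_0b(g)}\,\phi_i^*H(yg_i)/H(y).
\]

\begin{lemma}\label{lem:hecke}
There are small $0<\epsilon'<\epsilon$ with the following properties.
\begin{itemize}
\item In case {\rm(1)}, if $y\in Y(\epsilon)$, then $yg_i\in Y(\epsilon)$.
\item In case {\rm(2)}, if $y\in Y(\epsilon_1)$ with $\epsilon_1\leqslant\epsilon$, then $yg_i\in Y(\epsilon_1/p^2)$.
\item In case {\rm(3)}, if $y\in Y(\epsilon')$, then $yg_i\in Y(\epsilon)$.
\end{itemize}
Moreover, $|u_i(y)-1|\leqslant p^{-1/2}$ in each of these situations.
\end{lemma}

\begin{proof}
In case (1), $\phi_i$ is a prime-to-$p$ quasi-isogeny, so it preserves the canonical subgroup and the Hasse invariant. Thus $\phi_i^*H\equiv H\pmod p$, and any small $\epsilon\leqslant\frac12$ works for all such $g$ at once.

In cases (2) and (3), we may take $g_i=n_ig$ with $n_i\in U_p$ in the unipotent radical of $Q$. Changing the lift of $y$, we may assume $g_i=g$. In case (2), $A_{yg}$ is isomorphic to the result of two successive quotients by complements of the canonical subgroup. This gives the claimed inclusion.

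Now let $y\in Y(0)$, in either case. Let $\cM\subset\Lambda\otimes\Z_p$ be the multiplicative part of the Tate module. As $\cL_y$ is the canonical subgroup, $\cM$ is the graph of a map
\[
(\cL\cap\Lambda)\otimes\Z_p\longrightarrow p(\cL'\cap\Lambda)\otimes\Z_p.
\]
Both $g\vert_\cL$ and $g^{-1}\vert_{\cL'}$ are integral, so $g^{-1}(\cM\otimes\Q_p)$ is spanned by a graph of the same kind. Hence $yg\in Y(0)$. Projecting to $\cL$, we see that the multiplicative part of the new Tate module has index $p^{b(g)}$ in $\cM$. Therefore $\phi_i$ has determinant in $p^{-b(g)}\Z_p^\times$ on the cocharacter groups of the formal tori. A basis of such a group trivializes $\omega$, and in this trivialization $H\equiv1\pmod p$. Since $(p-1)\mid k_0$, we get $u_i(y)\equiv1\pmod p$.

It remains to spread this out. The correspondence extends to finite maps $p_1,p_2:Y'^*\to Y^*$ of Baily--Borel compactifications. The $u_i$ are the values of one analytic function $u=p^{k_0b(g)}p_2^*H/p_1^*H$ on $p_1^{-1}Y^*(\epsilon)$. By density of the interior classical points, on the Berkovich space of $p_1^{-1}Y^*(0)$ we have $|u-1|\leqslant p^{-1}$, and $p_2$ takes values in $Y^*(0)$. This space is the intersection of the decreasing compact sets $p_1^{-1}Y^*(\epsilon_1)$, $\epsilon_1>0$, and $Y^*(\epsilon)$ is a neighbourhood of $Y^*(0)$. So for $\epsilon_1$ small enough, $|u-1|\leqslant p^{-1/2}$ on $p_1^{-1}Y^*(\epsilon_1)$, and $p_2$ maps this set into $Y^*(\epsilon)$. Apply this first to $z_0$, to fix $\epsilon$, and then to the $z_w$, to fix $\epsilon'$.
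\end{proof}

\subsection{Proof of Theorem~\ref{thm:cong}}

For $s$ in a small $p$-adic disc around $0$, define
\[
(T_g^{(s)}F')(y)=\sum_iu_i(y)^s\,\phi_i^*F'(yg_i).
\]
If $s\geqslant0$ is an integer, then
\begin{equation}\label{eq:twist}
T_g(H^sF')=p^{-b(g)k_0s}H^s\,T_g^{(s)}F'.
\end{equation}
Choose $M$ with $\epsilon/p^{2M}\leqslant\epsilon'$. Let $\mathcal T$ consist of the operators $T_g$ of case (1), together with $p^aT_{z_0}$ and $p^aT_{z_0}^MT_{z_w}$ for $w\mid p$. Here $a$ is a large fixed integer. By Lemma~\ref{lem:hecke}, each $T\in\mathcal T$ gives operators $T^{(s)}$ on $B=B(\epsilon)$, depending analytically on $s$, and
\begin{equation}\label{eq:unif}
\|T^{(s)}\|\leqslant1,\qquad\sup_{T\in\mathcal T}\|T^{(s)}-T^{(0)}\|\to0\quad\text{as $s\to0$.}
\end{equation}
Write $\lambda(T)$ for the eigenvalue of $T$ on $F$.

The operator $T_{z_0}^{(s)}$ factors through restriction to $Y(\epsilon/p^2)$, so it is compact by Lemma~\ref{lem:B}(i). Fix a slope at least as large as the valuation of $\lambda(z_0)$. By Riesz theory in families \cite[Part~A]{Col}, after shrinking the disc, the projectors $\pi_s$ onto the part of $B$ with at most that slope have constant finite rank $D$ and depend analytically on $s$. We have $\pi_0F=F$.

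Take $s=p^n$ with $n$ large. By Lemma~\ref{lem:B}(ii) and \eqref{eq:twist}, $H^{-s}S_{j_n}$ is a finite-dimensional subspace of $B$, on which the $T^{(s)}$ act and commute. It contains $F$, because $H^sF$ is a cusp form. On this subspace $\pi_s$ is a polynomial in $T_{z_0}^{(s)}$. Hence
\[
N_n=\pi_s(H^{-s}S_{j_n})
\]
is a Hecke-stable subspace of $H^{-s}S_{j_n}$ of dimension $D_n\leqslant D$. It contains $F_n=\pi_sF$, and $F_n\to F\neq0$. By \eqref{eq:unif}, there are $0<\eta_n<1$ tending to $0$ such that
\[
\|(T^{(s)}-\lambda(T))F_n\|\leqslant\eta_n\|F_n\|\quad\text{for all $T\in\mathcal T$.}
\]

The field $L$ has finitely many extensions of degree at most $D$. After enlarging $L$, independently of $n$, we may therefore put the action on $N_n$ in triangular form, with diagonal systems of eigenvalues $\theta_1,\dots,\theta_{D_n}$. We claim that one of them satisfies
\begin{equation}\label{eq:close}
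|\theta_i(T)-\lambda(T)|\leqslant\eta_n^{1/D}\quad\text{for all $T\in\mathcal T$.}
\end{equation}
If not, choose for each $i$ an operator $T_i$ violating this bound. The product $\prod_i(T_i^{(s)}-\theta_i(T_i))$ kills $N_n$, and its factors have norm at most $1$. Applying it to $F_n$ gives $\prod_i|\lambda(T_i)-\theta_i(T_i)|\leqslant\eta_n$, a contradiction.

Take an eigenvector in $N_n$ whose eigenvalues satisfy \eqref{eq:close}, and multiply it by $H^s$. For large $n$ its $T_{z_0}$-eigenvalue is nonzero, so it is also an eigenvector for $T_{z_w}$, $w\mid p$. By \eqref{eq:twist}, it is a cusp form in $S_{j_n}$ on which each $T_g$ acts by
\[
p^{-b(g)j_n}\lambda_n(g),\qquad\text{where $\lambda_n(g)\in L$ and $\lambda_n(g)\to\lambda(g)$,}
\]
uniformly for $g$ in case (1). Let $\Sigma_n$ be a cuspidal representation to which this form has nonzero projection. Then (i) holds.

The units in case (1) act through a fixed finite group, so $\lambda_n$ is trivial on them for large $n$. The eigenvalues of $T_{z_0}$ and of the $T_{z_w}$, $w\mid S$, are nonzero. So they come from unramified exponents $\mu_{n,\ell}$, with
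\[
\delta_P^{-1/2}(z_w)\mu_{n,\ell}(z_w)=p^{-b(z_w)j_n}\lambda_n(z_w).
\]
Comparing with \eqref{eq:lambda}, we find $\alpha_{n,w}=\lambda_n(z_w)/\lambda(z_w)$, which proves (ii).\qed

\section{Proof of Theorem~\ref{thm:B} and Corollary~\ref{cor:C}}\label{sec:proof}

\subsection{Preliminaries}

\begin{lemma}\label{lem:unr}
If $\Pi$ is balanced and unramified above $p$, then \eqref{loc} holds.
\end{lemma}

\begin{proof}
Suppose $p$ does not split. The local parameter is conjugate-symplectic and is a sum of unramified characters. Those with $\nu^2\neq1$ occur in pairs $\nu,\nu^{c\vee}$. The trivial character is conjugate-orthogonal, so it has even multiplicity. Since the dimension is even, so does the quadratic character.
\end{proof}

\begin{lemma}\label{lem:aux}
For every even $k>2$ there is a balanced cuspidal representation $\Pi_1$ of $\GL_2(\A_K)$ with weights $\pm\frac{k-1}2$, satisfying \eqref{sgn}, and with $\rH^1_f(K,V_{\Pi_1})=0$.
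\end{lemma}

\begin{proof}
Let $\eta_K$ be the quadratic character of $K$. By \cite[Cor.~B]{RR}, there is a newform $g$ of weight $k$, prime level, and trivial character with $L(\frac12,g)L(\frac12,g\otimes\eta_K)\neq0$. Let $\Pi_1$ be its base change to $K$. It is cuspidal because $g$ has a Steinberg component, and it has root number $+1$ because its central value is nonzero. By Kato's theorem \cite[Thm.~14.2]{Kato}, which holds for every $p$, the Selmer groups of $V_g$ and $V_g\otimes\eta_K$ over $\Q$ vanish. Their direct sum is $\rH^1_f(K,V_{\Pi_1})$.
\end{proof}

\subsection{Proof of the main theorem}

Let $\Pi$ and $p$ be as in Theorem~\ref{thm:B}, and assume that $L(\frac12,\Pi)=0$.

\subsubsection*{The cusp form}
Put $\Pi_0=\Pi$. If $p$ does not split, take $t=0$. If $p$ splits, take $t=m$, and choose $\Pi_1,\dots,\Pi_m$ by Lemma~\ref{lem:aux}, with distinct weights exceeding those of $\Pi$ in absolute value. Then \eqref{eq:sym} holds, and Theorem~\ref{thm:cusp} gives a holomorphic cuspidal representation $J$ of $G_r$.

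We claim that $\sigma_p$ is a summand of a representation induced from the Siegel parabolic of $G_h$. If $p$ does not split, this follows from \eqref{loc} and the construction of tempered packets by induction. If $p=w\bar w$ splits, then $h=2m$, and the Siegel Levi subgroup of $G_h(\Q_p)=\GL_{4m}(K_w)$ is $\GL_{2m}\times\GL_{2m}$. The claim then holds because
\[
\sigma_p\simeq\Pi_w\times(\Pi_{1,w}\times\dots\times\Pi_{m,w}).
\]
By \eqref{eq:sub} and Frobenius reciprocity, $\nm^{-1/2}$ is a $P$-exponent of every $J_\ell$ and a $Q$-exponent of $J_p$. Choose a large finite set $S$, containing all the primes below the ramification of $\Pi'$, and let $\Sigma_n$ be given by Theorem~\ref{thm:cong} for $\Sigma=J$.

\subsubsection*{The Galois representations}
Put
\[
W=V_\Pi\oplus V_{\Pi_1}\oplus\dots\oplus V_{\Pi_t}\oplus\Qb(1).
\]
The $\Pi_i$ are tempered. So at every finite place $w$, the Frobenius eigenvalues on the kernel of monodromy in ${\rm WD}(W\vert_{G_w})$ have complex absolute value at most $q_w^{-1/2}$. Thus \eqref{eq:W} holds, for any $C$.

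By \eqref{eq:inf}, $\Sigma_n$ is regular for large $n$; let $\rho_n=\rho(\Sigma_n)$. At a split place $w\nmid S$,
\[
\tr\rho_n(\Frob_w)=q_w^{-r}t_w(\Sigma_n),\qquad1+\tr W(\Frob_w)=q_w^{-r}t_w(J).
\]
These places have density one. By Theorem~\ref{thm:cong}(i) and \v Cebotarev's theorem, $\tr\rho_n$ takes values in $L$ and converges uniformly to $1+\tr W$. A semisimple representation with traces in $L$ can be realized over an extension whose degree is bounded in terms of the dimension. So after enlarging $L$, we may assume that $W$ and all the $\rho_n$ are defined over $L$.

Fix one split place $w\nmid S$. Among the eigenvalues of $\Frob_w$ on $\mathbf 1\oplus W$, counted with multiplicity, exactly one ordered pair has ratio $q_w$, by purity. By continuity of roots, $\rho_n(\Frob_w)$ has at most one such pair for large $n$. A summand $\Xi[d]$ in the parameter of $\Sigma_n$ accounts for at least $(d-1)\dim\Xi$ such pairs. Hence this parameter has one of the two shapes allowed in Lemma~\ref{lem:exp}. In particular, $\rho_n$ is unramified outside $S$, and each of its constituents is pure of weight $0$, $-1$, or $-2$.

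\subsubsection*{The local conditions}
We have verified condition (a) of \S\ref{sec:alg}, and we turn to (b). For $w\mid S$ and large $n$, let $\nu_{n,w}$ be the unramified character of $G_w$ sending geometric Frobenius to the unit $\alpha_{n,w}^{-1}$. These characters converge to $\mathbf 1$.

If $w\nmid p$, Lemma~\ref{lem:exp}(i) and \eqref{eq:lgc} show that $\alpha_{n,w}$ is a Frobenius eigenvalue on the inertia invariants of $\rho_n$. So (b) holds with $\chi_{n,w}=\nu_{n,w}$.

If $w\mid p$ and $q_w=p^{f_w}$, the same results show that $q_w^{-j_n}\alpha_{n,w}$ is an eigenvalue of $\varphi^{f_w}$ on $\Dc(\rho_n\vert_{G_w})$. Put
\[
\chi_{n,w}=\nu_{n,w}\,\chi_{\rm cyc}^{-j_n}.
\]
These characters converge to $\mathbf 1$, as $j_n=k_0p^n$ and $(p-1)\mid k_0$. Now $\varphi^{f_w}$ has a nonzero fixed vector in $\Dc(\rho_n\otimes\chi_{n,w})$, and by Galois descent so does $\varphi$. By \eqref{eq:inf}, the Hodge jumps of $\rho_n$ are at least $-j_n-C$ for some $C\geqslant0$ independent of $n$. So those of $\rho_n\otimes\chi_{n,w}$ are at least $-C$, and (b) holds for this $C$.

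\subsubsection*{Conclusion}
Let $\rho_n'$ and $d$ be as in Lemma~\ref{lem:constituent}, and suppose that $d=1$. For each $w\mid p$, the character $\rho_n'\otimes\chi_{n,w}$ is then crystalline with $\varphi^{f_w}=1$, so its Hodge jumps add up to zero. Therefore the jumps of $\rho_n'$ at the two $p$-adic embeddings of $K$ add up to $-2j_n$. This means that $\rho_n'$ comes from an algebraic Hecke character of weight $-2j_n$. But its weight is $0$, $-1$, or $-2$, a contradiction for large $n$.

Hence $d>1$, and Theorem~\ref{thm:alg} gives $\rH^1_f(K,W)\neq0$. We have $\rH^1_f(K,V_{\Pi_i})=0$ for $i\geqslant1$ by construction, and
\[
\rH^1_f(K,\Q_p(1))=\cO_K^\times\otimes\Q_p=0.
\]
It follows that $\rH^1_f(K,V_\Pi)\neq0$, which proves Theorem~\ref{thm:B}.\qed

\subsection{Proof of the $p$-converse for symmetric powers}

Let $f$, $n=2m-1$, and $\chi$ be as in Corollary~\ref{cor:C}, and let $k$ be the weight of $f$. By \cite{NT}, $\Sym^nf$ is a cuspidal automorphic representation of $\GL_{2m}(\A_\Q)$. As $f$ has no complex multiplication, $\Sym^nV_f$ remains irreducible over $K$, so the base change \cite{AC} of $\Sym^nf$ is cuspidal. Let $\Pi$ be its twist by $\chi$. Since $\chi^c=\chi^{-1}$, it is conjugate self-dual. Its weights are $(k-1)(m-i+\frac12)$ for $1\leqslant i\leqslant2m$, so it is balanced, and
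\[
V_\Pi\simeq(\Sym^nV_f)(1-m)\otimes\chi.
\]

If $p\nmid N$, the parameter of $\Sym^nf$ at $p$ is $X_0\oplus X_0^\vee$, where $X_0=\nu\oplus\nu^3\oplus\dots\oplus\nu^n$ for an unramified character $\nu$. Thus \eqref{loc} holds, with $X$ the restriction of $X_0$ twisted by $\chi$. Corollary~\ref{cor:C} now follows from Theorem~\ref{thm:B}.\qed

\end{document}
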